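\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),nosep}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}\newcommand{\A}{\mathcal A}\newcommand{\EE}{\mathbf E}
\newcommand{\e}{\varepsilon}\newcommand{\lcm}{\operatorname{lcm}}

\title{\bfseries A bound of fixed tower height for monochromatic $\{x,y,x+y,xy\}$ in the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every $r$-coloring of $\{1,\ldots,N\}$ contains a monochromatic set $\{x,y,x+y,xy\}$ with $x>y\geq3$ as soon as $N\geq\exp_{11}(Cr\log r)$, where $\exp_{11}$ is the eleven-fold iterated exponential and $C$ is an absolute constant. This is a quantitative form of Hindman's conjecture. The proof uses only classical Fourier analysis and does not rely on the recent qualitative solution of the conjecture.
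\end{abstract}

\tableofcontents

\section{Introduction}

Hindman \cite{Hin79} asked whether the pattern $\{x,y,x+y,xy\}$ must appear in one color whenever $\N$ is finitely colored. Moreira \cite{Mor17} obtained the three terms $\{x,x+y,xy\}$. The full pattern was found in prime fields by Green and Sanders \cite{GS16}, and in $\mathbb Q$ by Bowen and Sabok \cite{BS24} and by Alweiss \cite{Alw23}. In September 2026, a preprint of OpenAI \cite{OAI26} settled the conjecture in $\N$, for sums and products of any number of variables. That proof uses ultrafilter limits, the inverse theorem for the Gowers norms and nilpotent polynomial recurrence, and it gives no numerical bound for the smallest configuration.

Quantitative work has followed the analytic approach of Richter \cite{Ric25}. Green and Sawhney \cite{GS25} showed that $N\geq\exp\exp(r^{50})$ forces a monochromatic pair $\{x+y,xy\}$ in any $r$-coloring of $[N]$, for large $r$. Richter and Tsinas \cite{RT26} extended the analytic approach to $\{x,x+y,xy\}$. They proposed two further goals: to make such arguments effective, and to combine them with Ramsey theory so as to capture the fourth term $y$.

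In this paper we achieve both goals at once.

\subsection{Statement of main results}

Let $\mathcal H(r)$ be the least $N$ such that every $r$-coloring of $[N]$ contains a monochromatic set $\{x,y,x+y,xy\}$ with $x>y\geq3$. Write $\exp_k$ for the $k$-fold iterate of $\exp$.

\begin{Theorem}\label{main}
There is an absolute constant $C$ such that, for every $r\geq2$,
\[
\mathcal H(r)\leq \exp_{11}(Cr\log r).
\]
\end{Theorem}

To our knowledge, no explicit upper bound for $\mathcal H(r)$ was known for any $r\geq3$. The main feature of Theorem \ref{main} is that the number of exponentials does not grow with $r$. We have not optimized this number, and we do not treat sums and products of three or more variables.

At least two exponentials are necessary. Give the odd numbers one color, and color an even number $x$ by $\lfloor\log_2v_2(x)\rfloor$, where $v_2$ is the $2$-adic valuation. The odd class is sum-free and every other class is product-free, so
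\[
\mathcal H(r)\geq2^{2^{r-1}}.
\]

\subsection{The avoidance density}

Call a set \emph{free} if it contains no $\{x,y,x+y,xy\}$ with $x>y\geq3$, and call a coloring free if its color classes are. Fix a large integer $K$. For $A\subseteq\N$ and $x,y\in\N$, put
\[
\Lambda_A(x,y)=\{\lambda\in[K]\colon \lambda y\in A\text{ and }\lambda xy\in A\}.
\]
When $A$ is the color class of $x$ we write $\Lambda(x,y)$. This is the set of $\lambda$ for which $\{x,\lambda y,\lambda xy\}$ is monochromatic. We measure the size of such sets as follows.

\begin{Definition}[Avoidance density]
For $\Lambda\subseteq[K]$, let $d(\Lambda)$ be the largest density of a set $E\subseteq(\Z/K^{10}\Z)^2$ in which no two elements differ by $(\lambda,\lambda^2)$ with $\lambda\in\Lambda$.
\end{Definition}

Thus $\Lambda$ is small when $d(\Lambda)$ is large. We will show that in a free coloring, for suitable random $x$ and $y$,
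\begin{equation}\label{heart}
\PP\big(d(\Lambda(x,y))\leq J^{-2}\big)\leq 4r/J\qquad\text{for all }J\in[K].
\end{equation}
The function $d$ is supermultiplicative under unions. Hence \eqref{heart}, which concerns one pair $(x,y)$ at a time, produces a single dilation $\lambda$ that destroys many monochromatic triples $\{x,y,xy\}$ simultaneously. Repeated dilation leads to an edge-colored complete graph with no monochromatic triangle, contradicting Ramsey's theorem. Each repetition loses only a power of the success probability. All the expensive parameters are chosen once, outside this iteration, and this is why the tower has fixed height.

Several ingredients are taken from earlier work. As in \cite{RT26}, we study the whole family of dilates $u\mapsto1_A(au)$, and we remove the term $xy$ by Cauchy--Schwarz over its factorizations. Rescaling some variables while preserving the conditions already secured is an idea of Alweiss \cite{Alw23}. The divisor weights of Section \ref{sec:transfer}, and the idea of attaching them to sums, come from \cite{OAI26}. That paper also shows the importance of a success probability that is independent of the complexity of the structured models. We handle the weights in the manner of Green and Tao \cite{GT08}. Our inverse theorem is a local integer analogue of an estimate in \cite[Section 2]{GS16}, and its proof uses dual functions as in Peluse and Prendiville \cite{PP24}. The energy increment across scales follows the pattern of \cite{GS25}. The new ingredients are the estimate \eqref{heart}, its use in the iteration, and the $\Z^2$-stationarity behind it (Lemma \ref{stationary}).

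\subsection*{Structure of the paper}

Section \ref{sec:prelim} records Weyl estimates and the basic properties of $d$. Section \ref{sec:reform} states a local theorem and a transference principle, and deduces Theorem \ref{main}. The transference principle is derived from the local theorem in Section \ref{sec:transfer}. Section \ref{sec:inverse} contains the inverse theorem, and Section \ref{sec:local} proves the local theorem.

\subsection*{Notation}

We write $[N]=\{1,\ldots,\lfloor N\rfloor\}$, $\T=\R/\Z$ and $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. The symbol $\E$ denotes an average or an expectation. A function is \emph{$1$-bounded} if its modulus is at most $1$. All implied constants are absolute. We put $\Delta_bh(w)=h(w+b)\overline{h(w)}$, and for a finite arithmetic progression $I$,
\[
\|h\|_I=\sup_{\alpha,\beta\in\R}\big|\E_{w\in I}\,h(w)e(\alpha w+\beta w^2)\big|.
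\]
Auxiliary letters are local to the section in which they are introduced, unless we say otherwise.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weyl estimates}

\begin{Lemma}\label{weyl}
There is an absolute constant $C_0$ such that the following holds for $0<\delta<1/2$, $R\geq\delta^{-C_0}$ and integers $H,H'\geq R$.
\begin{enumerate}
\item If $|\E_{t\in[H]}e(\alpha t+\gamma t^2)|\geq\delta$, then some $q\in[R]$ satisfies $\|q\alpha\|\leq R/H$ and $\|q\gamma\|\leq R/H^2$.
\item If $\E_{s\in[H']}|\E_{t\in[H]}e((\alpha+\beta s)t+\gamma t^2)|\geq\delta$, then some $q\in[R]$ satisfies $\|q\alpha\|\leq R/H$, $\|q\beta\|\leq R/(HH')$ and $\|q\gamma\|\leq R/H^2$.
\item If $m\in\N$, $R\geq\delta^{-C_0^m}$ and $|\E_{t_1,\ldots,t_m\in[H]}e(\gamma(t_1\cdots t_m)^2)|\geq\delta$, then some $q\in[R]$ satisfies $\|q\gamma\|\leq R/H^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i) is Weyl's inequality in the form of \cite[Proposition 4.3]{GT12}.

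For (ii) we use the following fact \cite[Lemma 3.2]{GT12}. If $H'\geq\delta^{-O(1)}$ and $\beta s$ lies in an arc of length $\eta\leq\delta/2$ for at least $\delta H'$ values $s\in[H']$, then $\|q\beta\|\leq\eta\delta^{-O(1)}/H'$ for some positive integer $q\leq\delta^{-O(1)}$. By (i) and pigeonholing, there is $q_1\leq\delta^{-O(1)}$ such that $\|q_1\gamma\|\leq\delta^{-O(1)}/H^2$, and $\|q_1(\alpha+\beta s)\|\leq\delta^{-O(1)}/H$ for $\delta^{O(1)}H'$ values of $s$. The quoted fact gives $q_2\leq\delta^{-O(1)}$ with $\|q_1q_2\beta\|\leq\delta^{-O(1)}/(HH')$. Any one of these $s$ then gives the bound on $\|q_1q_2\alpha\|$.

For (iii), the case $m=1$ is contained in (i). If $m>1$, apply (i) in $t_1$. There are $q\leq\delta^{-O(1)}$ and a proportion $\delta'\geq\delta^{O(1)}$ of tuples with $\|q\gamma(t_2\cdots t_m)^2\|\leq\delta^{-O(1)}/H^2$. So the Fej\'er kernel of order $h=\lceil4/\delta'\rceil$ has mean at least $2$ at the points $q\gamma(t_2\cdots t_m)^2$. It follows that $|\E\, e(pq\gamma(t_2\cdots t_m)^2)|\geq1/(2h)$ for some $p\in[h]$, and we conclude by induction.
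\end{proof}

\subsection{Properties of the avoidance density}

Part (iii) below uses a van der Corput measure, in the spirit of \cite{KMF78}.

\begin{Lemma}\label{avoid}
Let $\Lambda,\Lambda'\subseteq[K]$.
\begin{enumerate}
\item $d(\Lambda\cup\Lambda')\geq d(\Lambda)d(\Lambda')$.
\item For every $\psi\colon\Z^2\to[0,1]$,
\[
\E_{v\in[K^{10}]^2}\,\psi(v)\prod_{\lambda\in\Lambda}\big(1-\psi(v+(\lambda,\lambda^2))\big)\leq d(\Lambda)+2K^{-8}.
\]
\item Let $0<\delta<1/2$. There is $K_0\leq\exp(\delta^{-O(1)})$ such that for every $K\geq K_0$, some probability measure $\pi$ on $[K]$ satisfies $\pi([K]\setminus\Lambda)\geq d(\Lambda)-\delta$ for all $\Lambda$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), intersect an extremal set for $\Lambda$ with a random translate of one for $\Lambda'$.

For (ii), select each $v\in\Z^2$ independently with probability $\psi(v)$. Let $E$ consist of the selected $v\in[K^{10}-K^2]^2$ for which no $v+(\lambda,\lambda^2)$ with $\lambda\in\Lambda$ is selected. Modulo $K^{10}$, the set $E$ has no forbidden difference. Now take the expectation of its size.

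For (iii), put $R=\lceil(\delta/2)^{-C_0}\rceil$, $W=R!$, $Z=\lceil2/\delta\rceil$, $G=100RW$ and $K_0=G^{Z+1}$. Let $\pi$ be the law of $\lambda=W^mt$, where $m$ is uniform in $[Z]$ and then $t$ is uniform in $[G^{Z+1-m}]$. Given $\alpha,\beta\in\T$, let $c_m$ be the mean of $e(\alpha\lambda+\beta\lambda^2)$ conditional on $m$. Suppose $|c_m|\geq\delta/2$. By Lemma \ref{weyl}(i), we have $\|\alpha\lambda\|,\|\beta\lambda^2\|\leq1/100$ for every $\lambda$ arising from any $m'>m$, so $\operatorname{Re}c_{m'}\geq0$. Therefore
\[
\operatorname{Re}\E_{\lambda\sim\pi}\,e(\alpha\lambda+\beta\lambda^2)\geq-\delta/2-1/Z\geq-\delta .
\]
Let $E$ be extremal for $\Lambda$, with density $d=d(\Lambda)>0$. By Fourier expansion and Parseval's identity, the $\pi$-average of the density of $E\cap(E-(\lambda,\lambda^2))$ is at least $d^2-\delta d$. It is also at most $d\cdot\pi([K]\setminus\Lambda)$.
\end{proof}

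\section{Local reformulation of the main result}\label{sec:reform}

The core of the paper is the following statement. It gives \eqref{heart} on a finite neighborhood of \emph{every} pair $(x,y)$ in which $x$ is much larger than $y$.

\begin{Theorem}[Main local theorem]\label{local}
For every sufficiently large $K$ there are an integer $U$ with $K^3\leq U\leq\exp_4(K^{O(1)})$ and a non-empty set $\A\subseteq[U]$ with the following property. Let $A\subseteq\N$ be free, let $x,y\in\N$ satisfy $y\geq3$ and $x>KU^2y$, and let $J\in[K]$. Choose $(a,c,u)$ uniformly from $\A\times\A\times[U]$, and put $x'=a(x+uy)$ and $y'=acy$. Then
\[
\PP\big(x'\in A\text{ and }d(\Lambda_A(x',y'))\leq J^{-2}\big)\leq3/J.
\]
\end{Theorem}

To apply Ramsey's theorem, we need the same estimate for the edges of a multiplicatively labeled complete graph.

\begin{Proposition}[Transference principle]\label{transfer}
Let $K$ be sufficiently large and let $\max(r,3)\leq n\leq K$. There are an integer $N\leq\exp_7(K^{O(1)})$ and random positive integers $z_{ij}$, $1\leq i<j\leq n$, such that:
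\begin{enumerate}
\item $z_{ij}z_{jk}=z_{ik}$ for $i<j<k$, and $\lambda z_{ij}/\lambda'\in[N]$ for all $\lambda,\lambda'\in[K]$;
\item for every free $r$-coloring of $[N]$, all $i<j<k$ and all $\lambda_j,\lambda_k,J\in[K]$,
\[
\PP\Big(d\big(\Lambda(\lambda_jz_{jk}/\lambda_k,\ z_{ij}/\lambda_j)\big)\leq J^{-2}\Big)\leq4r/J.
\]
\end{enumerate}
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{transfer}]
Let $n=3\cdot r!$, so that every $r$-coloring of the edges of the complete graph on $[n]$ has a monochromatic triangle. Define
\[
\delta_{n-1}=(10rn^2)^{-1},\qquad\delta_i=\delta_{i+1}^{3n^2}\quad(1\leq i\leq n-2).
\]
Then $1/\delta_1\leq\exp_3(O(r\log r))$. Apply Lemma \ref{avoid}(iii) with $\delta=\delta_1$ to obtain a measure $\pi$ on $[K]$, where $K$ is sufficiently large and $1/\delta_1\leq K\leq\exp_4(O(r\log r))$. Proposition \ref{transfer} provides the $z_{ij}$ and an integer $N\leq\exp_{11}(O(r\log r))$. Suppose that $[N]$ has a free $r$-coloring.

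Let $\lambda_1,\ldots,\lambda_n$ have law $\pi$, independently of each other and of the $z_{ij}$. Give the edge $ij$ the color of $x_{ij}=\lambda_iz_{ij}/\lambda_j$. Let $\Omega_i$ be the event that $\{i,\ldots,n\}$ spans no monochromatic triangle. We show by downward induction that $\PP(\Omega_i)\geq\delta_i$. Since $\Omega_1$ is empty, this is a contradiction.

The case $i=n-1$ is trivial. Suppose $\PP(\Omega_{i+1})\geq\delta:=\delta_{i+1}$, and let $J=\delta^{-2}\in[K]$. Since $x_{ik}=x_{ij}x_{jk}$, some triangle $i<j<k$ is monochromatic exactly when $\lambda_i$ belongs to
\[
\Lambda=\bigcup_{j,k\,:\,i<j<k}\Lambda(x_{jk},z_{ij}/\lambda_j).
\]
Neither $\Lambda$ nor $\Omega_{i+1}$ involves $\lambda_i$. The union has at most $n^2/2$ terms. By Proposition \ref{transfer}(ii) and Lemma \ref{avoid}(i), we have $d(\Lambda)\geq J^{-n^2}=\delta^{2n^2}$ outside an event of probability at most $2rn^2/J\leq\delta/2$. Hence
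\[
\PP(\Omega_i)\geq\tfrac{\delta}{2}\big(\delta^{2n^2}-\delta_1\big)\geq\delta^{3n^2}=\delta_i.\qedhere
\]
\end{proof}

\section{Proof of the transference principle}\label{sec:transfer}

In this section we derive Proposition \ref{transfer} from Theorem \ref{local}. The difficulty is that $z_{jk}$ is a product of several variables, so its law is far from invariant under the shifts $x\mapsto x+uy$. We show that this law is pseudorandom, which is enough.

\subsection{The random labels}

Let $U$ and $\A$ be given by Theorem \ref{local}, so that $n\leq K\leq U^{1/3}$. Put
\[
X=\exp_3(U^3),\quad w=\frac{\log X}{\sqrt{\log\log X}},\quad\Pi=\prod_{p\leq w}p\leq4^w,\quad X_l=X^{U^{4l}},\quad N=\lceil X_n\rceil,
\]
where $p$ denotes a prime. Then $N\leq\exp_7(K^{O(1)})$. Call an integer \emph{rough} if it is coprime to $\Pi$.

Choose the following variables independently. For $l\in[n]$, let $\sigma_l$ be a uniform divisor of $\Pi^U$. For $l\in[n-1]$, let $t_l$ be a uniform rough integer in $(X_l,(1+w^{l-n})X_l]$. Define
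\[
\mu_l=\Pi^{2U\cdot5^{n-l}}\sigma_l,\qquad z_{ij}=\frac{\mu_i}{\mu_j}\,t_i\cdots t_{j-1}.
\]
For $\lambda\in[K]$ we have $\lambda\sigma_l\mid\Pi^{2U}$, and therefore $\Pi(\lambda\mu_j)^2\mid\mu_i$ whenever $i<j$. Also $K\mu_1\leq X$ and $t_1\cdots t_l\leq X_l^2$. Part (i) of the proposition follows.

Now fix $i<j<k$. Let $s=t_j\cdots t_{k-2}$, an empty product being $1$, and define
\[
\nu(T)=\E_s\,s1_{s\mid T}\leq X_{k-2}^2\qquad(T\in\Z).
\]
Let $\mathcal T$ be the set of rough integers $T$ with $1<T/(X_j\cdots X_{k-1})\leq1+w^{k-1-n}$.

We use one counting fact. If $q$ is rough, then an interval of length $\ell$ contains $\phi\ell/q+O(\Pi)$ rough integers in each class modulo $q$, where $\phi=\prod_{p\leq w}(1-1/p)\geq1/w$. In particular,
\begin{equation}\label{divis}
\PP(q\mid t_l)\leq2/q\ \text{ if }q\leq X_l^{1/2},\qquad\PP(q\mid t_l)\leq w^{n+1}/q\ \text{ for all }q.
\end{equation}
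We always have $s=(1+O(w^{k-2-n}))X_j\cdots X_{k-2}$. So for each $s$, the set $\{t\colon st\in\mathcal T\}$ agrees with the range of $t_{k-1}$ up to a proportion $O(1/w)$. Thus for $1$-bounded $F$,
\begin{equation}\label{law}
\E\,F(t_j\cdots t_{k-1})=\E_{T\in\mathcal T}\,\nu(T)F(T)+O(1/w).
\end{equation}

\subsection{Correlations of the weight}

\begin{Lemma}\label{corr}
Let $m\leq4U$, and let $h_1,\ldots,h_m$ be integers with $|h_l|\leq X_{j-1}^4$. Then the average $\E_{T\in\mathcal T}\prod_l\nu(T+h_l)$ is at most $\exp((\log\log X)^2)$. If the $h_l$ are distinct, it equals $1+O(e^{-U^2})$.
\end{Lemma}

\begin{proof}
Let $s_1,\ldots,s_m$ be independent copies of $s$. Let $\mathcal S$ be the event that $\gcd(s_l,s_{l'})\mid h_l-h_{l'}$ for all $l\neq l'$. By the Chinese remainder theorem and the counting fact, the average equals
\begin{equation}\label{crt}
\E\Big(1_{\mathcal S}\,\frac{s_1\cdots s_m}{\lcm(s_1,\ldots,s_m)}\Big)+O(1/X).
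\end{equation}
Let $\Omega(q)$ count the prime factors of $q$ with multiplicity. Summing \eqref{divis} over factorizations of $q$ gives $\PP(q\mid s)\leq w^{2n^2}n^{\Omega(q)}/q$ for all $q$, and $\PP(q\mid s)\leq2^nn^{\Omega(q)}/q$ for $q\leq X_j^{1/2}$. Note that $(2n)^m\leq e^{U^2}$. So if $q_1,\ldots,q_m$ range over the integers composed of primes from a finite set $\mathcal Q\subseteq(w,\infty)$, then
\begin{equation}\label{euler}
\sum_{q_1,\ldots,q_m}\frac{n^{\Omega(q_1\cdots q_m)}}{\lcm(q_1,\ldots,q_m)}\leq\prod_{p\in\mathcal Q}\sum_{b\geq0}\Big(\frac{(2n)^m}p\Big)^b\leq\exp\Big(2e^{U^2}\sum_{p\in\mathcal Q}\frac1p\Big).
\end{equation}
Taking all primes in $(w,X_n]$ bounds \eqref{crt} by $\exp(O(e^{U^2})\log\log X)$. This proves the first claim, as $\log\log X=e^{U^3}$.

Now let the $h_l$ be distinct, and put $\Delta=\prod_{l<l'}|h_l-h_{l'}|\leq X_j^{1/2}$. A positive integer up to $X_n$ has at most $\log X_n/\log w\leq\eta w$ prime factors above $w$, where $\eta=e^{-U^3/3}$.

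On $\mathcal S$, the fraction in \eqref{crt} is unchanged if each $s_l$ is replaced by $q_l=\gcd(s_l,\Delta)$. Indeed, its $p$-adic valuation is the sum of all but the largest of the $v_p(s_l)$, and these are at most $v_p(\Delta)$. The case $q_1=\cdots=q_m=1$ contributes at most $1$. By \eqref{euler}, applied to the primes above $w$ dividing $\Delta$, the other cases contribute at most
\[
2^{nm}\big(\exp(2e^{U^2}\eta)-1\big)=O(e^{-U^2}).
\]
For the lower bound, \eqref{divis} gives $\PP(p\mid s)\leq2n/w$ for each prime $p>w$. So the $s_l$ are pairwise coprime with probability at least $1-2nm^2\eta$, and then the integrand in \eqref{crt} equals $1$.
\end{proof}

\subsection{Removing the shifts}

\begin{proof}[Proof of Proposition \ref{transfer}(ii) assuming Theorem \ref{local}]
Let $\mathcal E(x,y)$ be the indicator of $d(\Lambda(x,y))\leq J^{-2}$. Let $T$ be uniform in $\mathcal T$, independently of everything else, and put
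\[
x_0=\frac{\lambda_j\mu_j}{\lambda_k\mu_k},\quad x=x_0T,\quad Y=t_i\cdots t_{j-1},\quad y=\frac{\mu_i}{\lambda_j\mu_j}Y,\quad h=\frac y{x_0}.
\]
Then $h$ is a multiple of $\Pi$, and $3\leq h\leq y\leq X_{j-1}^3$, while $x\geq X_j$. Applying Theorem \ref{local} to each color class, we always have
\[
\E_{a,c\in\A}\E_{u\in[U]}\,\mathcal E\big(ax_0(T+uh),acy\big)\leq3r/J.
\]
Multiply by $\prod_{u'\in[U]}\nu(T+u'h)$, take expectations and use Lemma \ref{corr}. On the left, replace $T$ by $T-uh$. This costs $O(X_{k-2}^{2U}Uh/|\mathcal T|)=O(1/X)$. We obtain
\begin{equation}\label{tilt}
\E_{a,c,u}\,\E\,\nu(T)(1+D)\,\mathcal E(ax,acy)\leq3r/J+O(K^{-2}),
\end{equation}
where $D=\prod_{u'\in[U]\setminus\{u\}}\nu(T+(u'-u)h)-1$.

We claim that $D$ contributes $O(K^{-2})$. Fix $a,c,u,\sigma_i,\sigma_k$ and write $\sigma=\sigma_j$. Then $x$ depends only on $(\sigma,T)$, $y$ only on $(\sigma,Y)$, and $xy$ only on $(T,Y)$. Also $h$ is a fixed multiple of $Y/\sigma^2$, so we may write $D=D_{\sigma,Y}(T)$. The function $\mathcal E(ax,acy)$ is a sum of at most $r4^K$ products $F_1(x)F_2(y)F_3(xy)$ of indicator functions. Apply Cauchy--Schwarz with weight $\nu(T)$, first in $(T,Y)$ to remove $F_3$ and then in $T$ to remove $F_1$. This gives
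\[
\big|\E\,\nu(T)DF_1F_2F_3\big|^4\leq8\,\E_{\sigma,\sigma',Y,Y'}\big|\E_T\,\nu(T)D_{\sigma,Y}D_{\sigma',Y}D_{\sigma,Y'}D_{\sigma',Y'}\big|.
\]
The four factors $D$ involve $4(U-1)$ non-zero shifts. If these are distinct, we expand the product, and Lemma \ref{corr} shows that the inner average is $O(e^{-U^2})$.

The numbers $Y,Y'$ are rough, whereas $\sigma,\sigma'$ and the $u'-u$ have no prime factor above $w$. So two shifts can coincide only if $Y=Y'$ or $(\sigma'/\sigma)^2$ is a ratio of two elements of $[U]$. Since $\Pi^U$ has more than $\exp\sqrt{\log X}$ divisors, this has probability $O(U^2\exp(-\sqrt{\log X}))$. By the first bound of Lemma \ref{corr}, these cases also contribute $O(e^{-U^2})$. The total contribution of $D$ is therefore $O(r4^Ke^{-U^2/4})$, which proves the claim.

Delete $D$ from \eqref{tilt}. By \eqref{law}, we may replace the weighted variable $T$ by $t_j\cdots t_{k-1}$, after which $(x,y)$ is the pair in the proposition. Finally, the substitution $(\sigma_i,\sigma_k)\mapsto(ac\sigma_i,\sigma_k/a)$ turns $(x,y)$ into $(ax,acy)$. It changes the law of $(\sigma_i,\sigma_k)$ by $O(\log U/U)=O(K^{-2})$ in total variation. Thus $\E\,\mathcal E(x,y)\leq3r/J+O(K^{-2})\leq4r/J$.
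\end{proof}

\section{A quadratic inverse theorem}\label{sec:inverse}

For a single $\rho$, the pattern $(s,t,s+t,s+\rho t)$ is controlled by the Gowers $U^3$-norm. The next lemma shows that when $\rho$ varies, ordinary quadratic phases are the only obstruction.

\begin{Lemma}\label{onevar}
There is an absolute constant $C_1$ such that the following holds. Let $0<\delta<1/2$ and $m,T,V,H\in\N$. Assume that every positive integer up to $\delta^{-C_1^m}$ divides $V$, and that $H\geq P^{20m}$, where $P=VT$. Let $h\colon\Z\to\C$ be $1$-bounded. Let $\rho=(q_1\cdots q_m)^2$, with the $q_i$ independent and uniform in $[P]$. Suppose that with probability at least $\delta$ there are $1$-bounded $F,G,h'$, depending on $\rho$, with
\begin{equation}\label{fourterm}
\big|\E_{s,t\in[H]}\,F(s)G(t)h(s+t)h'(s+\rho t)\big|\geq\delta.
\end{equation}
Then $\E_{w\in[2H]}\|h\|_{w+V[T]}\geq\delta^{O(1)}$.
\end{Lemma}

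\begin{proof}
Write $A\gtrsim B$ for $A\geq\delta^{O(1)}B$. We take $C_1$ large compared with all these exponents, so that errors $O(H^{-1/10})$ are negligible. We may assume that $h$ is supported on $[2H]$. Put $\tau=\rho-1\leq H^{1/10}$, and write $\widehat\phi(\zeta)=H^{-1}\sum_w\phi(w)e(-\zeta w)$.

We twice use the following consequence of Cauchy--Schwarz. If $M$ vectors of norm $O(1)$ all have inner product $\gtrsim1$ in modulus with one vector of norm $O(1)$, then $\gtrsim M^2$ pairs of them have inner product $\gtrsim1$ in modulus. The exponents do not depend on $M$.

\emph{Step 1: a frequency shared with the dual function.} Fix $\rho$ satisfying \eqref{fourterm}, and set
\[
\mathcal D(t)=\E_{s\in[H]}F(s)h(s+t)h'(s+\rho t),\qquad\Xi(s,t)=F(s)\overline{\mathcal D(t)}h(s+t).
\]
Then $\E_{s,t}\,\Xi(s,t)h'(s+\rho t)=\E_t|\mathcal D(t)|^2\geq\delta^2$. Let $v_0$ be a sufficiently large fixed power of $1/\delta$. The translation $(s,t)\mapsto(s+\rho v,t-v)$ preserves $s+\rho t$. So the translates $\Xi_v(s,t)=\Xi(s+\rho v,t-v)$, $v\in[v_0]$, all correlate with one function on $[H]^2$. As $\langle\Xi_v,\Xi_{v'}\rangle$ differs negligibly from $\langle\Xi_{v-v'},\Xi\rangle$, there are $\gtrsim v_0$ integers $|v|\leq v_0$ with
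\[
\big|\E_{s,t}\,\Delta_{\rho v}F(s)\cdot\mathcal D(t)\overline{\mathcal D(t-v)}\cdot\Delta_{\tau v}h(s+t)\big|\gtrsim1.
\]
Expand the last factor by Fourier inversion. By Parseval's identity, we can discard the frequencies at which the transform of the second or third factor is small. Thus for each such $v$ there is $\zeta_v\in\T$ with
\begin{equation}\label{shared}
\big|\E_t\,\mathcal D(t)\overline{\mathcal D(t-v)}e(\zeta_vt)\big|\gtrsim1,\qquad\big|\widehat{\Delta_{\tau v}h}(\zeta_v)\big|\gtrsim1.
\end{equation}

\emph{Step 2: a relation between two derivatives of $h$.} Define
\[
Y_v(s,t)=h(s+t-v)h'(s+\rho t-\rho v)e(-\zeta_vt),\qquad Y'_v(w)=h(w+\tau v)e(-\zeta_vw).
\]
After expanding $\mathcal D(t-v)$, the bounds \eqref{shared} say that $Y_v$ correlates with $\overline{F(s)}\mathcal D(t)$, and that $Y_v'$ correlates with $h$ for the measure $H^{-1}\sum_w$. So the tensors $Y_v\otimes Y'_v$ all correlate with one vector. As $v_0$ is large, there are $v<v'$ with both $|\langle Y_v,Y_{v'}\rangle|\gtrsim1$ and $|\langle Y'_v,Y'_{v'}\rangle|\gtrsim1$. With $b=v'-v$ and $\zeta=\zeta_{v'}-\zeta_v$, these read
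\begin{equation}\label{both}
\big|\E_{s,t}\,\Delta_bh(s+t-v')h''(s+\rho t)e(\zeta t)\big|\gtrsim1,\qquad\big|\widehat{\Delta_{\tau b}h}(\zeta)\big|\gtrsim1,
\end{equation}
for some $1$-bounded $h''$. In the first bound, translate $(s,t)$ by $(\rho p,-p)$ and average over $p\in[H^{1/2}]$. Cauchy--Schwarz gives
\[
1\lesssim\frac1H\sum_w\big|\E_p\,\Delta_bh(w+\tau p)e(-\zeta p)\big|^2=\int_\T\big|\E_p\,e(p(\tau\xi-\zeta))\big|^2\,d\omega_b(\xi).
\]
Here $d\omega_b=H|\widehat{\Delta_bh}(\xi)|^2d\xi$ has mass at most $2$. Hence $\omega_b\{\xi\colon\|\tau\xi-\zeta\|\leq H^{-2/5}\}\gtrsim1$.

\emph{Step 3: varying $\rho$.} By pigeonholing, we may take $b\in[2v_0]$ independent of $\rho$. The measure $\omega_b$ does not depend on $\rho$ either. So by Fubini's theorem there is one $\xi\in\R$ such that, with probability $\gtrsim1$, the second bound in \eqref{both} holds for some $\zeta$ with $\|\tau\xi-\zeta\|\leq H^{-2/5}$.

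Put $\tilde h(w)=h(w)e(-\xi w^2/(2b))$. Up to a constant of modulus one, $\Delta_{\tau b}\tilde h(w)$ equals $\Delta_{\tau b}h(w)e(-\tau\xi w)$. Partition $[2H]$ into intervals $I$ of length between $H^{3/10}$ and $2H^{3/10}$. On each of them $e((\tau\xi-\zeta)w)$ is constant up to a negligible error. Therefore a proportion $\gtrsim1$ of the intervals satisfy
\[
\E_\rho\big|\E_{w\in I}\Delta_{\tau b}\tilde h(w)\big|^2\gtrsim1.
\]
Fix such an $I$, and let $d\omega_I=|I|^{-1}|\sum_{w\in I}\tilde h(w)e(-\alpha w)|^2d\alpha$, a measure of mass at most $1$. Since $\tau b\leq H^{1/5}$, the inner average differs negligibly from $\int e(\tau b\alpha)\,d\omega_I$. Hence
\[
\iint\big|\E_\rho\,e(\rho b(\alpha-\alpha'))\big|\,d\omega_I(\alpha)\,d\omega_I(\alpha')\gtrsim1.
\]
Choose $\alpha'$ so that the integrand is $\gtrsim1$ on a set of $\alpha$ of $\omega_I$-measure $\gtrsim1$. For these $\alpha$, Lemma \ref{weyl}(iii) gives $q\leq R=\delta^{-O(C_0^m)}$ with $\|qb(\alpha-\alpha')\|\leq R/P^2$. As $qb\mid V$, we get $\|V(\alpha-\alpha')\|\leq VR/P^2\leq1/(100T)$. Consequently
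\[
\frac1{|I|}\sum_w\big|\E_{p\in[T]}(\tilde h1_I)(w+Vp)e(-\alpha'Vp)\big|^2=\int\big|\E_{p\in[T]}e(pV(\alpha-\alpha'))\big|^2d\omega_I(\alpha)\gtrsim1.
\]
Apart from $O(P)$ boundary terms, each non-zero summand has $w\in I$ and is at most $\|h\|_{w+V[T]}$. Averaging over $I$ finishes the proof.
\end{proof}

We now define the set $\A$. Given a large integer $Q$, put
\begin{equation}\label{folner}
\A=\Big\{\prod_{p\leq Q\text{ prime}}p^{e_p}\colon Q^3<e_p\leq2Q^3\Big\},\qquad U=(\max\A)^2\leq\exp(O(Q^4)).
\end{equation}
For the rest of the paper, $(a,c,u)$ is uniform in $\A\times\A\times[U]$. Suppose that $q,q'$ are ratios of elements of $[Q]$ and that $s$ is an integer with $|s|\leq2Q$. Then $(qa,q'c,u+sc)$ has integer entries, and its law is within $O(1/Q)$ of that of $(a,c,u)$ in total variation. We refer to this as \emph{invariance}.

\begin{Proposition}[Inverse theorem]\label{inverse}
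For $0<\e<1/2$ there are $\kappa\in[\e^{O(1)},\e]$ and positive integers $B\leq\e^{-O(1)}$ and $R_1\leq\exp_2(\e^{-O(1)})$ with the following property. Let $T,V,H\in\N$ satisfy $R_1!\mid V$ and $(VT)^B\leq H\leq Q$. If $f,g,k$ and $h_{a,c}$ $(a,c\in\N)$ are real $1$-bounded functions with
\[
\big|\E_{a,c,u}\E_{t\in[H]}\,f(a,u)\,g(act)\,k(a^2ct,u)\,h_{a,c}(u+ct)\big|\geq\e,
\]
then $\E_{a,c,u}\|h_{a,c}\|_{u+cV[T]}\geq\kappa$.
\end{Proposition}

\begin{proof}
Put $m_0=\lceil8/\e^2\rceil$, $\delta=\e^2/40$, $B=20m_0$, $R_1=\lceil\delta^{-C_1^{m_0}}\rceil$ and $P=VT$. Since $Q\geq R_1!$, errors $O(1/Q)$ are negligible. Write $\Phi(a,c,u,t)=f(a,u)g(act)h_{a,c}(u+ct)$. For $q_1,\ldots,q_{m_0}\in[P]$, let
\[
\Phi_i=\Phi\big(a/(q_1\cdots q_i),\,c(q_1\cdots q_i)^2,\,u,\,t\big).
\]
These substitutions preserve $a^2c$. By invariance, $|\E\,k(a^2ct,u)\E_{i\in[m_0]}\Phi_i|\geq\e/2$, and so $\E_{i,i'}\E\,\Phi_i\Phi_{i'}\geq\e^2/4$. The terms $i=i'$ contribute at most $\e^2/8$.

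Average over $q_1,\ldots,q_{m_0}$, pick the best pair $i<i'$, and put $m=i'-i$. Using invariance again, we obtain, with $q=q_1\cdots q_m$,
\[
\E_{a,c,u}\E_{q_1,\ldots,q_m\in[P]}\E_{s,t\in[H]}\,\Phi(a,c,u+cs,t)\,\Phi(a/q,cq^2,u+cs,t)\geq\e^2/10.
\]
The integrand has the form \eqref{fourterm}, with $\rho=q^2$ and $h(w)=h_{a,c}(u+cw)$. So Lemma \ref{onevar} applies for a proportion at least $\e^2/20$ of the triples $(a,c,u)$. This yields $\E_{a,c,u}\E_{w\in[2H]}\|h_{a,c}\|_{u+cw+cV[T]}\geq\e^{O(1)}$, and invariance removes the shift $cw$.
\end{proof}

\section{Proof of the local statement}\label{sec:local}

Let $A,x,y,J$ be as in Theorem \ref{local}. For $a,b,z\in\N$ and $u\in\Z$, define
\[
f(a,u)=1_{u\geq1}1_A(a(x+uy)),\quad g(b)=1_{by<x}1_A(by),\quad k(z,u)=1_A(z(x+uy)y).
\]
Since $A$ is free,
\begin{equation}\label{free}
f(a,u)\,g(ac)\,k(a^2c,u)\,f(a,u+c)=0\qquad(a,c\in\N,\ u\in\Z).
\end{equation}
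Put $\Lambda(a,c,u)=\{\lambda\in[K]\colon g(\lambda ac)=k(\lambda a^2c,u)=1\}$. As $x>KU^2y$, the theorem asserts that
\begin{equation}\label{goal}
\E_{a,c,u}\,f(a,u)\,1_{d(\Lambda(a,c,u))\leq J^{-2}}\leq3/J.
\end{equation}

We first approximate $f$ locally by a function of quadratic phases. We then discard the phases that cannot interact with $g$ and $k$. The remaining phases turn out to be independent of $g$ and $k$. This gives a nearly stationary process on $\Z^2$, to which Lemma \ref{avoid}(ii) applies.

\subsection{Parameters}

Let $\e=K^{-10}$, and take $\kappa,B,R_1$ from Proposition \ref{inverse}. Using Bernstein polynomials, choose a polynomial $\mathsf p\colon[-1,2]\to[0,1]$ of degree $K^{O(1)}$ within $\kappa^2/1000$ of $t\mapsto\min(1,\max(0,t))$. Let $C_2$ be a sufficiently large absolute integer, and define in turn
\begin{gather*}
D_0=\lceil100/\kappa^2\rceil,\qquad L_\ell=(K\deg\mathsf p)^\ell,\qquad b_0=(4KL_{D_0})^{D_0},\qquad\eta=\e(8b_0)^{-K-1},\\
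R_2=\eta^{-C_2},\qquad M=R_2^{D_0},\qquad Z=M^2,\qquad R_3=\max(R_1,9^M),\qquad W=R_3!,\\
V=W^{2Z+3},\qquad N_{D_0+1}=V,\qquad N_\ell=N_{\ell+1}^{3B+3}\quad(\ell\in[D_0]),\qquad Q=N_1.
\end{gather*}
These depend only on $K$. We have $D_0\leq K^{O(1)}$, then $M\leq\exp(K^{O(1)})$, then $R_3\leq\exp_2(K^{O(1)})$, and finally $Q\leq\exp_3(K^{O(1)})$. Define $\A$ and $U$ by \eqref{folner}. Then $K^3\leq U\leq\exp_4(K^{O(1)})$, as required.

\subsection{Quadratic models}

Let $\mathcal P(c,N)$ be the partition of $\Z$ obtained by splitting each interval $(bcN,(b+1)cN]$, $b\in\Z$, into classes modulo $c$. Its \emph{blocks} have the form $u_0+c[N]$. For $c\in\A$, the set $[U]$ is a union of blocks of $\mathcal P(c,N_\ell)$, and $\mathcal P(cV,N_{\ell+1})$ refines $\mathcal P(c,N_\ell)$.

An \emph{$\ell$-model along $c$} is a function $S$ on $\Z$ which, on each block of $\mathcal P(c,N_\ell)$, has the form
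\[
S(u_0+cs)=\Psi(\Theta(s)).
\]
Here $\Theta$ is a polynomial of degree at most $2$ with coefficients in $\T^\ell$, and $\Psi\colon\T^\ell\to[0,1]$ is a trigonometric polynomial of degree at most $L_\ell$ in each variable. Both may depend on the block.

By compactness, there is an $\ell$-model $S^\ell_{a,c}$ along $c$ that is closest to $f(a,\cdot)$ in mean square on every block. Put $\mathcal E_\ell=\E_{a,c,u}|f(a,u)-S^\ell_{a,c}(u)|^2\in[0,1]$. Choose $D\in[D_0]$ with $\mathcal E_D-\mathcal E_{D+1}\leq1/D_0$, and write
\[
S_{a,c}=S^D_{a,c},\qquad N=N_D,\qquad N'=N_{D+1},\qquad L=L_D.
\]

\begin{Lemma}\label{regular}
Suppose that, on each block of $\mathcal P(cV,N')$, the function $\varphi_{a,c}$ equals $\Phi(\Theta,\theta)$. Here $\Theta$ is the polynomial belonging to $S_{a,c}$, $\theta$ is any real quadratic polynomial, and $\Phi\colon\T^{D+1}\to[-1,1]$ is a trigonometric polynomial of degree at most $KL$ in each variable. Then
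\[
\E_{a,c,u}\big(f(a,u)-S_{a,c}(u)\big)\varphi_{a,c}(u)\leq\kappa/4.
\]
\end{Lemma}

\begin{proof}
Otherwise $\E|f-S-\kappa\varphi/4|^2\leq\mathcal E_D-\kappa^2/16$. Truncating $S+\kappa\varphi/4$ to $[0,1]$ can only bring it closer to $f$, and $\mathsf p(S+\kappa\varphi/4)$ is a $(D+1)$-model along $cV$. By invariance under $c\mapsto cV$,
\[
\mathcal E_{D+1}\leq\mathcal E_D-\kappa^2/16+\kappa^2/500+O(1/Q),
\]
contrary to the choice of $D$.
\end{proof}

Take $\varphi=\cos2\pi\theta$, with the best $\theta$ on each block. This shows that $\|f(a,\cdot)-S_{a,c}\|_{I'}$ has mean at most $\kappa/4$, where $I'$ is the block of $\mathcal P(cV,N')$ containing $u$. Apart from at most $2N'$ points, $u+cV[N'^2]$ is a union of such blocks. So by invariance,
\begin{equation}\label{uniform}
\E_{a,c,u}\|f(a,\cdot)-S_{a,c}\|_{u+cV[N'^2]}\leq\kappa/2.
\end{equation}

\subsection{Separating $y$ from $xy$}

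Choose $a,c\in\A$, a block $I=u_0+c[N]\subseteq[U]$ of $\mathcal P(c,N)$, and
\[
m\in[Z],\qquad j,l\in[M],\qquad s\in[N],\qquad t\in[H_m],\quad\text{where }H_m=N'^{\,3B+1}/W^{2m},
\]
uniformly and in this order. Let $\EE$ denote the expectation over all these choices. Put
\[
\mu=\mu_{jl}=2^{M+2j-l}W^m,\qquad(a^*,c^*,u^*)=(2^{l-j}a,\ \mu tc,\ u_0+cs).
\]
For $\lambda\in[K]$ we have
\begin{equation}\label{sizes}
\lambda\mu W\mid V,\qquad H_m\geq N'^{\,3B},\qquad\lambda\mu H_m\leq N/N'.
\end{equation}
By invariance, the law of $(a^*,c^*,u^*)$ is within $O(1/Q)$ of that of $(a,c,u)$. Write $f^*=f(a^*,u^*)$ and $\Lambda^*=\Lambda(a^*,c^*,u^*)$.

The purpose of these coordinates is that $a^*c^*=2^{M+j}W^mact$ and $(a^*)^2c^*=2^{M+l}W^ma^2ct$. Thus, once $a,c,I,m$ are fixed,
\begin{equation}\label{rect}
g(\lambda a^*c^*)\text{ depends only on }(j,t),\quad k(\lambda(a^*)^2c^*,u^*)\text{ depends only on }(l,s,t).
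\end{equation}

For $|i|<M$, write $S_{2^ia,c}(u_0+cs)=\Psi_i(\Theta_i(s))$ on $I$. We abbreviate $\Psi=\Psi_{l-j}$ and $\Theta=\Theta_{l-j}$.

\begin{Lemma}\label{vanish}
For every $\lambda\in[K]$, we have $\EE\,f^*1_{\lambda\in\Lambda^*}\Psi(\Theta(s+\lambda\mu t))\leq2\e$.
\end{Lemma}

\begin{proof}
With probability at least $1-1/N'$ we have $s+\lambda\mu t\in[N]$, and then the last factor equals $S_{a^*,c}(u^*+\lambda c^*)$. By \eqref{free}, we may subtract $f(a^*,u^*+\lambda c^*)$ from it.

Fix $m,j,l$, and use invariance to take $a'=2^{l-j}a$ and $c'=\lambda\mu c$ as new variables. We arrive at the average in Proposition \ref{inverse}, with $H=H_m$ and $h_{a',c'}=S_{a',c'/(\lambda\mu)}-f(a',\cdot)$. By \eqref{sizes}, that proposition applies with $T=N'^2$ and with $V/(\lambda\mu)$ in place of $V$. Its conclusion fails, by \eqref{uniform} and invariance. So the average is smaller than $\e$ in modulus.
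\end{proof}

\subsection{Resonant frequencies}

For $\theta=(\alpha,\beta)\in\T^2$ and $H\leq N$, put $|\theta|_H=H\|\alpha\|+HN\|\beta\|$. Call $\theta$ \emph{$(R,H)$-major} if $|q\theta|_H\leq R$ for some $q\in[R]$. We use three immediate rules.
\begin{enumerate}
\item The sum of an $(R,H)$-major and an $(R',H)$-major element is $(2RR',H)$-major.
\item Let $p\neq0$ be an integer. If one of $\theta,p\theta$ is $(R,H)$-major, the other is $(|p|R,H)$-major.
\item If $\theta$ is $(R,N)$-major and $p\in[N/H]$, then $p\theta$ is $(R,H)$-major.
\end{enumerate}

\medskip
In this subsection $a,c,I,m$ are fixed, and $H=H_m$. For $\xi\in\Z^D$, let $\theta_i(\xi)\in\T^2$ consist of the linear and quadratic coefficients of $\xi\cdot\Theta_i(s)$. This is additive in $\xi$. Let $\mathcal B$ be the set of $\xi\in\Z^D$ with entries of modulus at most $(K+1)L$, so that $|\mathcal B|\leq b_0$.

\begin{Definition}
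A frequency $\xi\in\mathcal B$ is \emph{biased} at $(j,l)$ if $\theta_{l-j}(\xi)$ is $(R_2,N)$-major. It is \emph{resonant} at $(j,l)$ if
\[
\partial(j,l,j',l';\xi)=\mu_{jl}\theta_{l-j}(\xi)-\mu_{j'l}\theta_{l-j'}(\xi)-\mu_{jl'}\theta_{l'-j}(\xi)+\mu_{j'l'}\theta_{l'-j'}(\xi)
\]
is $(R_2,H)$-major for at least $\eta^5M^2$ pairs $(j',l')\in[M]^2$. Let $\Gamma_{jl}\leq\Z^D$ be the group generated by the frequencies that are biased or resonant at $(j,l)$.
\end{Definition}

Let $\Psi'$ be the part of the Fourier expansion of $\Psi$ supported on $\Gamma_{jl}$. It is the average of the translates of $\Psi$ by the annihilator of $\Gamma_{jl}$, so it takes values in $[0,1]$. It does not depend on $s$ or $t$.

\begin{Lemma}\label{project}
\leavevmode
\begin{enumerate}
\item For each $\lambda\in[K]$, we have $\big|\E_{j,l,s,t}\,f^*1_{\lambda\in\Lambda^*}(\Psi-\Psi')(\Theta(s+\lambda\mu t))\big|\leq\e$.
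\item For all $j,l$, we have $\big|\E_s\big((\Psi-\Psi')(1-\Psi')^J\big)(\Theta(s))\big|\leq\e$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) By \eqref{rect}, the contribution of a frequency $\xi$ has the form
\[
\E_{s,t}\E_{j,l}\,G(j,t)\,G'(l,s,t)\,1_{\xi\notin\Gamma_{jl}}\,w_{jl}(s)\,e\big(\xi\cdot\Theta_{l-j}(s+\lambda\mu_{jl}t)\big),
\]
with $G,G',w$ all $1$-bounded. Apply Cauchy--Schwarz twice, doubling $j$ and then $l$. The fourth power of the modulus of the contribution is at most
\[
\E_{j,l,j',l'}\,1_{\xi\notin\Gamma_{jl}}\,\E_s\big|\E_t\,e\big(\lambda(\alpha+2\beta s)t+\gamma t^2\big)\big|,
\]
where $(\alpha,\beta)=\partial(j,l,j',l';\xi)$ and $\gamma$ does not depend on $s,t$. If the average over $s$ is at least $\eta^5$, then $(\alpha,\beta)$ is $(R_2,H)$-major by Lemma \ref{weyl}(ii). A frequency outside $\Gamma_{jl}$ is not resonant, so the display is at most $2\eta^5\leq\eta^4$. Summing over $\xi$ gives the bound $b_0\eta\leq\e$.

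(ii) The frequencies of $(\Psi-\Psi')(1-\Psi')^J$ lie in $\mathcal B\setminus\Gamma_{jl}$, and its Fourier coefficients are $1$-bounded. These frequencies are not biased, so $|\E_se(\xi\cdot\Theta(s))|\leq\eta$ for each of them by Lemma \ref{weyl}(i).
\end{proof}

The next lemma is the key point. A resonant frequency, after scaling by $\mu_{jl}$, often splits into a function of $j$ plus a function of $l$. A phase that correlates with $g$ and $k$ must often be constant in $(j,l)$. Since $\mu_{jl}$ is itself a \emph{product} of a function of $j$ and a function of $l$, only major frequencies can do both.

\begin{Lemma}\label{indep}
Let $\xi\in\mathcal B$. Let $\mathcal N$ be the set of $(j,l)$ such that $\xi\in\Gamma_{jl}$ and $W^m\theta_{l-j}(\xi)$ is not $(R_3,H)$-major. Then for all $1$-bounded $G,G',w$ and all $\gamma_{jl}\in\T$,
\[
\big|\E_{j,l,s,t}\,1_{\mathcal N}(j,l)\,G(j,t)\,G'(l,s,t)\,w_{jl}(t)\,e\big(\xi\cdot\Theta_{l-j}(s)+\gamma_{jl}st\big)\big|\leq\eta.
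\]
\end{Lemma}

\begin{proof}
Suppose not. Cauchy--Schwarz in $(l,s,t)$ gives
\[
\E_{j,j',l}\,1_{\mathcal N}(j,l)\,\E_t\big|\E_s\,e\big(\xi\cdot\Theta_{l-j}(s)-\xi\cdot\Theta_{l-j'}(s)+(\gamma_{jl}-\gamma_{j'l})st\big)\big|\geq\eta^2.
\]
Apply Lemma \ref{weyl}(ii) with the roles of $s$ and $t$ exchanged. For at least $\eta^2M^3/2$ triples $(j,j',l)$, we have $(j,l)\in\mathcal N$, and $\theta_{l-j}(\xi)-\theta_{l-j'}(\xi)$ is $(R_2,N)$-major. Pigeonholing $l-j'$, we find $\theta^*\in\T^2$ and $\mathcal N_1\subseteq\mathcal N$ of size at least $\eta^2M^2/4$ such that
\begin{equation}\label{constant}
\theta_{l-j}(\xi)-\theta^*\text{ is }(R_2,N)\text{-major for all }(j,l)\in\mathcal N_1.
\end{equation}

For each $(j,l)\in\mathcal N_1$, choose a basis $\xi_1,\ldots,\xi_{D'}$ of the rational span of $\Gamma_{jl}$ among the biased and resonant frequencies. By Cramer's rule,
\[
q_0\xi=q_1\xi_1+\cdots+q_{D'}\xi_{D'},\qquad q_p\in\Z,\quad q_0\neq0,\quad|q_p|\leq D!\,((K+1)L)^D\leq1/\eta.
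\]
Let $\mathcal R$ be the set of $p$ for which $\xi_p$ is resonant at $(j,l)$. The data $D',(q_p),(\xi_p),\mathcal R$ take at most $\eta^{-O(D_0)}$ values, so they are constant on a set $\mathcal N_2\subseteq\mathcal N_1$ of size at least $\eta^{O(D_0)}M^2$.

For $p\in\mathcal R$, choose $(j_p,l_p)\in[M]^2$ uniformly and independently. For each $(j,l)\in\mathcal N_2$, with probability at least $\eta^{5D_0}$, all the $\partial(j,l,j_p,l_p;\xi_p)$ are $(R_2,H)$-major. Fix a choice for which this holds on a set $\mathcal N_3\subseteq\mathcal N_2$ of size at least $\eta^{O(D_0)}M^2$. Since $C_2$ is large, $|\mathcal N_3|\geq M^{5/3}$.

Write $\theta\approx\theta'$ if $\theta-\theta'$ is $(M^{O(1)},H)$-major, and recall that $M=R_2^{D_0}$. By the three rules and \eqref{sizes}, every $(j,l)\in\mathcal N_3$ satisfies
\begin{align*}
q_0\mu_{jl}\theta^*&\approx\sum_{p=1}^{D'}q_p\mu_{jl}\theta_{l-j}(\xi_p)\\
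&\approx\sum_{p\in\mathcal R}q_p\big(\mu_{j_pl}\theta_{l-j_p}(\xi_p)+\mu_{jl_p}\theta_{l_p-j}(\xi_p)-\mu_{j_pl_p}\theta_{l_p-j_p}(\xi_p)\big).
\end{align*}
The last line is a function of $j$ plus a function of $l$.

A bipartite graph with $M$ vertices on each side and more than $2M^{3/2}$ edges contains a four-cycle. So $\mathcal N_3$ contains some $\{j,j'\}\times\{l,l'\}$ with $j\neq j'$ and $l\neq l'$. The alternating sum over these four pairs gives
\[
q_0\,(4^j-4^{j'})(2^{M-l}-2^{M-l'})\,W^m\theta^*\approx0.
\]
The integer multiplying $W^m\theta^*$ is non-zero and has modulus at most $8^M/\eta$. By the rules and \eqref{constant}, $W^m\theta_{l-j}(\xi)$ is $(8^MM^{O(1)},H)$-major. As $8^MM^{O(1)}\leq R_3$, this contradicts $(j,l)\in\mathcal N$.
\end{proof}

\subsection{Stationarity and the end of the proof}

Expand $\Theta(s+\lambda\mu t)=\Theta(s)+\lambda P_1+\lambda^2P_2$ in powers of $\lambda$. Thus, if $\theta_{l-j}(\xi)=(\alpha,\beta)$, then
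\begin{equation}\label{taylor}
\xi\cdot P_1=(\alpha+2\beta s)\mu t,\qquad\xi\cdot P_2=\beta\mu^2t^2.
\end{equation}
For $v=(v_1,v_2)\in\Z^2$, define
\[
\psi(v)=\Psi'\big(\Theta(s)+v_1P_1+v_2P_2\big),\qquad\Phi(v)=\psi(v)\prod_{\lambda\in\Lambda^*}\big(1-\psi(v+(\lambda,\lambda^2))\big).
\]
Let $\chi$ be the indicator of the event $d(\Lambda^*)\leq J^{-2}$.

\begin{Lemma}\label{stationary}
For every $v\in[K^{10}]^2$, we have $\EE\,\chi\Phi(v)=\EE\,\chi\Phi(0)+O(\e)$.
\end{Lemma}

\begin{proof}
Fix $a,c,I$. Call $m$ \emph{regular} if, for all $|i|<M$ and $\xi\in\mathcal B$,
\[
W^m\theta_i(\xi)\text{ is }(R_3,H_m)\text{-major}\quad\Longrightarrow\quad|W^m\theta_i(\xi)|_{H_m}\leq R_3/W.
\]
Recall that $W=R_3!$ and $H_{m+1}=H_m/W^2$. So if the hypothesis holds at $m$, the conclusion holds at every $m'>m$. Each pair $(i,\xi)$ therefore spoils at most one $m$, and at most $2Mb_0\leq\e Z$ values of $m$ are irregular. Fix a regular $m$.

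Split the average over $(j,l,s,t)$ according to the $2K$ values in \eqref{rect}. Each of the $4^K$ cases determines $\Lambda^*$ and $\chi$, and has an indicator of the form $G(j,t)G'(l,s,t)$. In each case, expand every factor $\Psi'$ or $1-\Psi'$ of $\Phi(v)$ in its Fourier series. We get at most $b_0^{K+1}$ terms, indexed by frequencies $\xi_\lambda\in[-L,L]^D$ for $\lambda\in\Lambda^*\cup\{0\}$. Each term has the form
\[
c_{jl}\,e\big(\xi\cdot\Theta(s)+(v_1\xi+\xi')\cdot P_1+(v_2\xi+\xi'')\cdot P_2\big),
\]
where $\xi=\sum\xi_\lambda\in\mathcal B$, $\xi'=\sum\lambda\xi_\lambda$ and $\xi''=\sum\lambda^2\xi_\lambda$. The coefficient $c_{jl}$ is $1$-bounded, does not depend on $v$, and vanishes unless $\xi\in\Gamma_{jl}$.

By \eqref{taylor} and Lemma \ref{indep}, the pairs $(j,l)\in\mathcal N$ contribute at most $\eta$ to the average of this term, both at $v$ and at $0$. For any other pair with $c_{jl}\neq0$, regularity gives $|W^m\theta_{l-j}(\xi)|_{H_m}\leq R_3/W$. We have $\mu/W^m\leq8^M$ and $\mu t\leq N$, so \eqref{taylor} yields
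\[
\|\xi\cdot P_1\|,\ \|\xi\cdot P_2\|\leq2\cdot8^MR_3/W\leq\eta K^{-10}.
\]
For these pairs, the values of the term at $v$ and at $0$ differ by $O(\eta)$. The total error is $O(4^Kb_0^{K+1}\eta)=O(\e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Since $1\leq(1-z)^J+Jz$ for $z\in[0,1]$,
\begin{equation}\label{split}
\EE\,\chi f^*\leq\EE\,f^*(1-\psi(0))^J+J\,\EE\,\chi f^*\psi(0).
\end{equation}

Consider the first term. For fixed $m,j,l$, the function $(1-\Psi')^J\circ\Theta$ is admissible in Lemma \ref{regular} for the pair $(a^*,c)$. That lemma, invariance and Lemma \ref{project}(ii) give
\begin{align*}
\EE\,f^*(1-\psi(0))^J&\leq\EE\,\Psi(\Theta(s))(1-\psi(0))^J+O(\e)\\
&\leq\EE\,\psi(0)(1-\psi(0))^J+O(\e)\leq1/J+O(\e).
\end{align*}

For the second term, we have pointwise
\[
f^*\psi(0)\leq\Phi(0)+\sum_{\lambda\in[K]}f^*1_{\lambda\in\Lambda^*}\psi(\lambda,\lambda^2).
\]
Here $\psi(\lambda,\lambda^2)=\Psi'(\Theta(s+\lambda\mu t))$. So each summand has expectation at most $3\e$, by Lemmas \ref{vanish} and \ref{project}(i). By Lemma \ref{stationary} and then Lemma \ref{avoid}(ii),
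\[
\EE\,\chi f^*\psi(0)\leq\EE\,\chi\,\E_{v\in[K^{10}]^2}\Phi(v)+O(K\e)\leq J^{-2}+O(K^{-8}).
\]

Substituting into \eqref{split} gives $\EE\,\chi f^*\leq2/J+O(K^{-7})$. The left side differs from that of \eqref{goal} by $O(1/Q)$. As $J\leq K$ and $K$ is large, \eqref{goal} follows. This proves Theorem \ref{local}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
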